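\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\nn{{\mathfrak n}}
\def\ad{\operatorname{ad}}

\begin{document}

\title[Regular cell complexes for all Coxeter groups]{Tame regular cell complexes in total positivity, for all Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hersh proved that the link of the identity in the totally nonnegative unipotent monoid of a semisimple group is a regular CW ball realizing Bruhat order, and Bao and He extended this to symmetrizable Kac--Moody groups. We prove it for every monoid satisfying three axioms modeled on Lusztig's parametrization, and we construct such a monoid for every Coxeter group. The parameters can be made to add, as they do classically, if and only if the group has no parabolic subgroup of type $H_3$. They can always be made to combine tropically. In the Kac--Moody case our homeomorphisms are semialgebraic, so closed cells and links are piecewise linear balls. We also prove the conjectures of Davis, Hersh and Miller that the fibers of Lusztig's maps are contractible regular CW complexes. The Poincar\'e conjecture is not used.
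\end{abstract}

\maketitle

\section{Introduction}

This paper strengthens the following theorem, conjectured by Fomin and Shapiro \cite{FS} and proved by Hersh \cite{He}.

\begin{theorem}[Hersh]\label{hersh}
Let $U_{\ge0}$ be the totally nonnegative part of a maximal unipotent subgroup of a split real semisimple group, and let $w\ne e$ lie in the Weyl group. The link of the identity in the closed Bruhat cell of $U_{\ge 0}$ indexed by $w$ is a regular CW ball whose closure poset is the Bruhat interval $(e,w]$. The links of its cells are also regular CW balls.
\end{theorem}

Galashin, Karp and Lam \cite{GKL} gave a second proof, which uses the Poincar\'e conjecture and also covers flag varieties. Bao and He \cite{BH1} extended these results to symmetrizable Kac--Moody groups. Further spaces are treated in \cite{BH2,HX1,HX2}.

These theorems have two limitations. First, they need a Lie-theoretic group, so the Coxeter group must be crystallographic. The motivating question of Bernstein, recorded in \cite{Bj}, asks for natural spaces attached to the lower Bruhat intervals of \emph{any} Coxeter group, and Fomin and Shapiro also hoped to go beyond finite Weyl groups. Second, the conclusions are purely topological. By the double suspension theorem, a semialgebraic set can be homeomorphic to a ball without being semialgebraically homeomorphic to one.

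We remove both limitations. Let $W$ be a Coxeter group with finitely many simple reflections $s_i$, $i\in I$. Let $\oplus$ denote either $+$ or $\max$, and write $|t|=t_1\oplus\dots\oplus t_d$ for $t\in\RR_{\ge0}^d$. The word \emph{tame} means semialgebraic or, more generally, definable in a fixed o-minimal expansion of the real field.

\begin{definition}\label{def}
Let $M$ be a monoid generated by elements $x_i(t)$, for $i\in I$ and $t\ge0$. For a word $Q=(i_1,\dots,i_d)$ and $t\in\RR^Q_{\ge0}=\RR^d_{\ge0}$, put $f_Q(t)=x_{i_1}(t_1)\cdots x_{i_d}(t_d)$. We call $M$ a \emph{Lusztig monoid} of type $W$ if the following hold.
\begin{itemize}
\item[(L1)] $x_i(0)=1$ and $x_i(a)x_i(b)=x_i(a\oplus b)$.
\item[(L2)] If $R$ is a reduced word for $w$, then $f_R$ maps $\RR_{>0}^R$ bijectively onto a set $M_w^\circ$ depending only on $w$. These sets are pairwise disjoint.
\item[(L3)] For all words $Q,Q'$, the set $\{(t,t'):f_Q(t)=f_{Q'}(t')\}$ is closed, tame and stable under positive scalars, and $|t|=|t'|$ on it.
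\end{itemize}
We call $M$ \emph{additive} if $\oplus=+$, and \emph{idempotent} if $\oplus=\max$.
\end{definition}

By (L3) we may define $|f_Q(t)|=|t|$. Put
\[
M_w=\bigcup_{u\le w}M_u^\circ,\qquad Y_w=\{p\in M_w:|p|=1\},\qquad Y_w^\circ=Y_w\cap M_w^\circ .
\]
The quotient topology from $f_R$ makes these into tame sets (Lemma~\ref{basic}). The monoid $U_{\ge0}$ of any Kac--Moody group, symmetrizable or not, is an additive semialgebraic Lusztig monoid, and $Y_w$ is then the usual link of the identity.

\begin{theorem}\label{main}
Let $M$ be a Lusztig monoid of type $W$, and let $w\neq e$.
\begin{enumerate}
\item The sets $Y_u^\circ$, for $e<u\le w$, form a regular CW decomposition of $Y_w$ in which every closed cell is tamely homeomorphic to a simplex. There is a tame homeomorphism from $Y_w$ to the order complex of $(e,w]$ that takes each $Y_u$ to the order complex of $(e,u]$.
\item For $u<w$, the same holds for every link of $M_u^\circ$ in $M_w$, with $(u,w]$ in place of $(e,w]$.
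\end{enumerate}
In particular, every tame triangulation of any of these spaces is a piecewise linear (PL) ball.
\end{theorem}

The next theorem shows that Theorem~\ref{main} applies to every Coxeter group. It also determines exactly when the classical rule $x_i(a)x_i(b)=x_i(a+b)$ can be kept.

\begin{theorem}\label{exist}
Let $W$ be a Coxeter group.
\begin{enumerate}
\item There is an idempotent Lusztig monoid of type $W$.
\item There is an additive Lusztig monoid of type $W$ if and only if $W$ has no standard parabolic subgroup of type $H_3$. It can then be chosen semialgebraic.
\end{enumerate}
\end{theorem}

The monoid in (1) consists of explicit operators on paths in a reflection representation. In simply laced type it is the tropical version of $U_{\ge0}$, in the sense of \cite{Lu2}. Together, the two theorems answer Bernstein's question for all Coxeter groups, in the sense in which \cite{He} answers it for finite Weyl groups. We do not construct complex varieties.

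Finally, we describe the fibers of $f_Q$ in the Kac--Moody case. For finite Weyl groups the following statement contains Conjectures C and D of Davis, Hersh and Miller \cite{DHM}. Here $\delta$ is the Demazure product, and a subword is identified with its set of positions.

\begin{theorem}\label{fibers}
Let $M=U_{\ge0}$ for a Kac--Moody group. Let $Q$ be a word and let $p\in M_w^\circ$, where $w\le\delta(Q)$. Then $f_Q^{-1}(p)$ is a contractible regular CW complex. Its cells are the sets $f_Q^{-1}(p)\cap\RR^P_{>0}$, for the subwords $P\subseteq Q$ with $\delta(P)=w$, and their closures are semialgebraic balls.
\end{theorem}

In finite type, \cite{DHM} shows that these strata are open cells and that their closure poset is contractible. The closest other result is that of Bao and He \cite{BH2}, who use the Poincar\'e conjecture to show that totally nonnegative braid varieties are regular CW balls. Those spaces lie in fibers of the same Bott--Samelson maps, over torus-fixed points.

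\subsection{Proof overview}
Hersh obtains $Y_w$ from a simplex by collapsing cells across families of curves. We also collapse cells, and condition (3) of Theorem~\ref{collapse} is a form of her least upper bound condition. However, we add one letter at a time: for $sw>w$, we obtain $Y_{sw}$ from the cone over $Y_w$. Each cell to be collapsed then has only two facets, and no changes of coordinates are needed. On closure posets this procedure is Reading's zipping \cite{Re}. The tame Hauptvermutung of Shiota and Yokoi makes PL topology available at each step. Sections~\ref{s:ball} and~\ref{s:collapse} provide these tools, and Section~\ref{s:main} proves Theorem~\ref{main}.

Section~\ref{s:exist} proves Theorem~\ref{exist}. The idempotent monoid is built from the Pitman transforms of Biane, Bougerol and O'Connell \cite{BBO}. Its generators are tropical analogues of the action of $U_{\ge0}$ on paths in Chhaibi's work \cite{Ch}. The additive monoids are glued from rank two pieces, following the construction of buildings by Ronan and Tits \cite{RT}, in which $H_3$ is also the exception. Our rank two pieces come from the moment problem on an interval. Section~\ref{s:fibers} proves Theorem~\ref{fibers}.

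\subsection{Potential further applications}
Lemma~\ref{recognize} may be able to replace the Poincar\'e conjecture in the regularity theorems for flag varieties as well, but we do not carry this out. We also leave open whether Theorem~\ref{fibers} holds for all Lusztig monoids.

\section{Background and terminology}

\subsection{Background in tame topology}
A \emph{tame map} is a continuous map with definable graph. Our examples use semialgebraic sets and the structure $\RR_{\exp}$, which is o-minimal by \cite{Wi}. We need the following facts from \cite[Chapters 8--10]{vdD}. A compact tame set has a tame triangulation compatible with any finite family of tame subsets. Tame sets are locally conic, again compatibly with such a family. The quotient of a compact tame set by a closed tame equivalence relation is a compact tame set, and the quotient map is tame.

\begin{theorem}[\cite{SY,Sh1}]\label{haupt}
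Tamely homeomorphic compact polyhedra are PL homeomorphic.
\end{theorem}

A \emph{tame ball} or \emph{tame sphere} is a set tamely homeomorphic to a simplex or to its boundary. By coning, a tame homeomorphism between the boundaries of two tame balls extends to the balls.

A \emph{tame regular CW complex} is a compact tame set partitioned into finitely many cells, such that the closure $\overline\sigma$ of each cell $\sigma$ is a union of cells and is a tame ball with interior $\sigma$. Its closure poset is graded by dimension. Coning one cell at a time gives a tame homeomorphism to the order complex of the closure poset, taking $\overline\sigma$ to the subcomplex on the cells $\le\sigma$.

Let $X$ be partitioned into finitely many tame strata, and let $X_0$ be a stratum of dimension $k$. Write $CL$ for the infinite cone over $L$, with apex $0$. A \emph{link} of $X_0$ in $X$ is a compact tame set $L$, partitioned into pieces indexed by the other strata, with the following property. Near some point of $X_0$, the set $X$ is tamely homeomorphic to $\RR^k\times CL$ near the origin. Under this homeomorphism $X_0$ corresponds to $\RR^k\times\{0\}$, and every other stratum corresponds to $\RR^k$ times the punctured cone over its piece.

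Links exist by triangulation. The links defined by Fomin and Shapiro are of this kind, by local conic structure and the rational product decomposition in \cite[Corollary 4.3]{FS}.

\subsection{Background on Coxeter groups}
See \cite{BB} for general facts. Let $m_{ij}$ be the order of $s_is_j$. The \emph{Demazure product} is defined by $\delta(\emptyset)=e$ and $\delta(i,Q)=\max\{\delta(Q),s_i\delta(Q)\}$. The Demazure products of the subwords of $Q$ are exactly the elements $u\le\delta(Q)$. A \emph{braid move} replaces a block $(i,j,i,\dots)$ of length $m_{ij}$ by $(j,i,j,\dots)$. A \emph{nil-move} replaces $(i,i)$ by $(i)$.

\begin{theorem}[Tits; see {\cite[Theorem 3.3.1]{BB}, \cite[Theorem 2.17]{Ro}}]\label{tits}
\
\begin{enumerate}
\item Any two reduced words for $w$ are connected by braid moves. Braid moves and nil-moves turn any word $Q$ into any reduced word for $\delta(Q)$.
\item Up to backtracking, every closed sequence of braid moves on reduced words is a product of conjugates of closed sequences of two kinds. The first kind is a square formed by two moves in disjoint positions. The second kind alters only a block of consecutive letters, all lying in a three-element set $J$ with $W_J$ finite.
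\end{enumerate}
\end{theorem}

\subsection{Background in total positivity}
Let $G$ be a split real Kac--Moody group \cite{Ku}, with opposite Borel subgroups $B^\pm$ and simple root subgroups $x_i(t)\in B^+$ and $y_i(t)\in B^-$. The monoid $U_{\ge0}$ is generated by the $x_i(t)$ with $t\ge0$. It injects into $G/B^-$, and $f_Q$ defines a morphism from $\RR^Q$ to the Schubert variety of $\delta(Q)$. Let $X_w^\circ=B^-wB^-/B^-\cong\RR^{\ell(w)}$ be the open cell of the Schubert variety of $w$. The following is essentially due to Lusztig \cite{Lu1}.

\begin{proposition}\label{km}
The monoid $U_{\ge0}$ is an additive semialgebraic Lusztig monoid. For a reduced word $R$ for $w$, the map $f_R$ is a diffeomorphism from $\RR^R_{>0}$ onto an open subset of $X^\circ_w$.
\end{proposition}

\begin{proof}
The map $z\mapsto y_{i_1}(z_1)\dot s_{i_1}\cdots y_{i_d}(z_d)\dot s_{i_d}B^-$ gives coordinates on $X_w^\circ$. For $t\ne0$ we have $x_i(t)\in y_i(1/t)\dot s_iB^-$, and $B^-$ acts on the line $X^\circ_{s_i}$ by affine maps. Hence $f_R(t)$ lies in $X_w^\circ$ and has coordinates $z_k=a_k/t_k+b_k$, where $a_k\neq0$ and $b_k$ are smooth functions of $t_1,\dots,t_{k-1}$. This proves the second assertion and the disjointness in (L2). Independence of $R$ reduces to finite rank two, where it is \cite[Proposition 2.7]{Lu1}.

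Axiom (L1) is clear, and the set in (L3) is cut out of an orthant by polynomial equations. The rest of (L3) follows from the automorphisms $x_i(t)\mapsto x_i(\lambda t)$ and the homomorphism $x_i(t)\mapsto t$ to $(\RR,+)$.
\end{proof}

\section{Criteria for tame balls}\label{s:ball}

The results of this section are consequences of Theorem~\ref{haupt}. Lemma~\ref{recognize} is a case of Shiota's uniqueness theorem for compactifications of tame manifolds \cite{Sh2}. We include the short proofs.

\begin{lemma}\label{newman}
If $B$ is a tame $n$-ball in a tame $n$-sphere $\Sigma$, then $\overline{\Sigma\setminus B}$ is a tame $n$-ball with boundary $\partial B$.
\end{lemma}

\begin{proof}
Triangulate the pair. By Theorem~\ref{haupt}, $B$ is a PL ball in a PL sphere. Now apply Newman's theorem \cite[Corollary 3.13]{RS}, which is the PL version of the statement.
\end{proof}

\begin{lemma}\label{local}
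Let $z$ be a vertex in a tame triangulation of a compact tame set $Z$. The PL type of the link of $z$ depends only on the tame germ of $Z$ at $z$.
\end{lemma}

\begin{proof}
Assume that $z$ is not isolated. Attach a simplex of dimension greater than $\dim Z$ to $Z$ by gluing one of its vertices to $z$. Two triangulations of $Z$ then give two polyhedra, which are PL homeomorphic by Theorem~\ref{haupt}. The homeomorphism preserves the new simplex and the closure $Z$ of its complement, hence also $z$. So the link does not depend on the triangulation. Triangulating compatibly with a compact tame neighborhood of $z$ shows that the link can be computed in that neighborhood.
\end{proof}

\begin{lemma}\label{recognize}
Let $X$ be a compact tame set that is locally tamely homeomorphic to a closed half-space of $\RR^n$. If the interior of the manifold $X$ is tamely homeomorphic to $\RR^n$, then $X$ is a tame ball.
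\end{lemma}

\begin{proof}
Assume $n\geq1$ and triangulate $X$. By Lemma~\ref{local} it is a PL manifold, so $\partial X$ has a PL collar. Form $\Sigma$ by attaching to $X$ a compact cone over $\partial X$. By the collar, the complement of the apex in $\Sigma$ is tamely homeomorphic to the interior of $X$, hence to $\RR^n$. Passing to one-point compactifications shows that $\Sigma$ is a tame sphere, hence a PL sphere. The attached cone is the star of a vertex, so it is a PL ball. Apply Lemma~\ref{newman}.
\end{proof}

\begin{lemma}\label{desuspend}
Let $L$ be a compact tame set. Suppose that $\RR^k\times CL$ near the origin is tamely homeomorphic to a half-space near a boundary point. Then $L$ is a tame ball.
\end{lemma}

\begin{proof}
Triangulate $L$. The link of the origin is the join $S^{k-1}*L$, which is a PL ball by Lemma~\ref{local}. In this join, $L$ is the link of a facet of $S^{k-1}$, so it is a PL ball or sphere. If it were a sphere, the join would be one too.
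\end{proof}

\section{A topological collapsing theorem}\label{s:collapse}

\begin{theorem}\label{collapse}
Let $K$ be a tame regular CW complex with distinct cells $a,b,c$, and let $q:K\to K'$ be a tame surjection. Assume the following.
\begin{enumerate}
\item The map $q$ is injective on $K\setminus(b\cup c)$.
\item There is a tame bijection $\theta:a\times[0,1]\to a\cup b\cup c$ with $\theta(y,0)=y$, $\theta(a\times\{1\})=b$ and $q(\theta(y,r))=q(y)$.
\item Every closed cell containing $a$ and $b$ contains $c$.
\end{enumerate}
Then the sets $q(\sigma)$, for the cells $\sigma\ne b,c$, make $K'$ a tame regular CW complex.
\end{theorem}

\begin{proof}
The nontrivial fibers of $q$ are the arcs $\theta(\{y\}\times[0,1])$. The sets $q(\sigma)$ with $\sigma\ne b,c$ partition $K'$, and $\overline{q(\sigma)}=q(\overline\sigma)$ is a union of such sets. We must show that $q(\overline\sigma)$ is a tame ball with interior $q(\sigma)$. If $c\not\subseteq\overline\sigma$, then $q$ is injective on $\overline\sigma$ by (3), and we are done. So assume $c\subseteq\partial\sigma$.

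We first put $\overline c$ in a standard form. Let $k=\dim a$. By (2), $\dim b=k$ and $\dim c=k+1$, so $\overline a$ misses $b$ and $c$. Since $q(\overline c)=q(\overline a)$, conditions (1) and (2) give $\overline c=\overline a\cup b\cup c$. Identify $\overline a$ with the unit ball of $\RR^k$, and put
\[
h(y)=\max(0,1-\|y\|),\qquad D=\{(y,z): \|y\|\le1,\ 0\le z\le h(y)\}.
\]
Define a bijection $D\to\overline c$ by $(y,rh(y))\mapsto\theta(y,r)$ for $y\in a$, and by $(y,0)\mapsto y$ for $y\in\partial a$. If a sequence in $D$ tends to $(y,0)$ with $y\in\partial a$, then every limit point of its image lies in $q^{-1}(q(y))=\{y\}$. The bijection is therefore continuous, hence a tame homeomorphism. It takes the vertical segments of $D$ to the fibers of $q$.

For a compact tame set $Z$ with $\overline c\subseteq Z\subseteq K$, call a tame homotopy $G_t:Z\to Z$, $0\le t\le1$, a \emph{shrinking} if $G_t$ is a homeomorphism for $t>0$, and $G_0$ is a surjection with the same fibers as $q|_Z$. Then $G_0$ induces a tame homeomorphism $q(Z)\to Z$.

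Suppose that $Z$ is the boundary of a tame ball $B\subseteq K$. Identifying $B$ with a Euclidean unit ball, we can extend a shrinking of $Z$ to one of $B$ by
\begin{equation}\label{cone}
G_t(rz)=r\,G_{\max(t,1-r)}(z),\qquad z\in Z,\quad 0\le r\le1.
\end{equation}
Indeed, this map preserves each concentric sphere, and is bijective on it unless $r=1$ and $t=0$.

Choose cells $c=\sigma_0<\sigma_1<\dots<\sigma_n=\sigma$ of consecutive dimensions. By Lemma~\ref{newman} and coning, the homeomorphism $\overline c\to D$ extends to a tame homeomorphism $\partial\sigma_1\to\RR^{k+1}\cup\{\infty\}$. In these coordinates, set
\[
G_t(y,z)=\begin{cases}(y,\ tz)&\text{if }0\le z\le h(y),\\
\bigl(y,\ th(y)+(2-t)(z-h(y))\bigr)&\text{if }h(y)\le z\le2h(y),\end{cases}
\]
and let $G_t$ be the identity elsewhere. This is a shrinking of $\partial\sigma_1$.

By Lemma~\ref{newman}, $\partial\sigma_{j+1}$ is the union of $\overline{\sigma_j}$ and a second tame ball, glued along $\partial\sigma_j$. Applying \eqref{cone} to both balls extends a shrinking of $\partial\sigma_j$ to one of $\partial\sigma_{j+1}$. We eventually obtain a shrinking of $\partial\sigma$. One more application of \eqref{cone} gives a tame homeomorphism $q(\overline\sigma)\to\overline\sigma$ that takes $q(\sigma)$ to $\sigma$.
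\end{proof}

\section{Proof of the regularity theorem}\label{s:main}

Let $M$ be a Lusztig monoid. By (L3), the rule $\lambda\cdot f_Q(t)=f_Q(\lambda t)$ defines an action of $\RR_{>0}$ on $M$ by automorphisms.

\subsection{First properties}

\begin{lemma}\label{basic}
We have $f_Q(\RR^Q_{>0})=M^\circ_{\delta(Q)}$. The sets $M_w$ have compatible structures of tame sets, in which $Y_w$ is compact, $M_w=CY_w$, and multiplication and all the maps $f_Q$ are tame. For a reduced word $R$ for $w$, the map $f_R:\RR^R_{>0}\to M_w^\circ$ is a homeomorphism, and $\overline{M_w^\circ}=M_w$.
\end{lemma}

\begin{proof}
If $s_iu>u$, then by (L2) the map $(t,p)\mapsto x_i(t)p$ is a bijection $\RR_{>0}\times M_u^\circ\to M^\circ_{s_iu}$. By (L1) it follows that $x_i(\RR_{>0})M^\circ_{s_iu}=M^\circ_{s_iu}$. The first claim follows by induction, and it gives $f_R(\RR^R_{\ge0})=M_w$.

By (L3), $Y_w$ is the quotient of $\{t\in\RR^R_{\ge0}:|t|=1\}$ by a closed tame equivalence relation. It is therefore a compact tame set, and scaling identifies $M_w$ with $CY_w$. The map $f_R$ is then tame and proper.

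Let $\delta(Q)\le w$. The graph of $f_Q:\RR^Q_{\ge0}\to M_w$ is definable by (L3). Suppose $t_n\to t$, and write $f_Q(t_n)=f_R(t_n')$. The $t'_n$ are bounded, and each of their limit points $t'$ satisfies $f_R(t')=f_Q(t)$ by (L3). So $f_Q$ is continuous, and it is proper because it preserves $|\cdot|$. The remaining claims follow because proper surjections are closed quotient maps and $f_R^{-1}(M_w^\circ)=\RR^R_{>0}$.
\end{proof}

By compactness, this structure on $Y_w$ agrees with any other for which $f_R$ is tame. In particular it is the usual one for $U_{\ge0}$.

\subsection{Collapsing a cone to obtain $Y_{sw}$}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
By Lemma~\ref{basic}, $\overline{Y_u^\circ}=Y_u$. So it suffices to show that the $Y_u^\circ$ make $Y_w$ a tame regular CW complex. We use induction on length. In length one, $Y_w$ is a point. Assume the claim for $w\neq e$, and let $s=s_i$ satisfy $sw>w$. Put
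\[
K=\{(t,p)\in\RR_{\ge0}\times M_w:\ t\oplus|p|=1\},\qquad \mu(t,p)=x_i(t)p.
\]
Then $\mu:K\to Y_{sw}$ is a tame surjection. Rescaling so that $t+|p|=1$ identifies $K$ with the compact cone over $Y_w$. Thus $K$ is a tame regular CW complex, with cells
\begin{align*}
A_u&=\{(t,p)\in K:t=0,\ p\in M_u^\circ\},&& e<u\le w,\\
C_u&=\{(t,p)\in K:t>0,\ p\in M_u^\circ\},&& e\le u\le w.
\end{align*}
The closure of $A_v$ is the union of the $A_u$ with $u\le v$. The closure of $C_v$ is the union of the $A_u$ and $C_u$ with $u\le v$. For $e<v\le sw$, Lemma~\ref{basic} gives
\[
\mu^{-1}(Y_v^\circ)=\begin{cases}A_v&\text{if }sv>v,\\ C_{sv}&\text{if }sv<v\text{ and }v\not\le w,\\ A_v\cup C_{sv}\cup C_v&\text{if }sv<v\le w.\end{cases}
\]
In the first two cases $\mu$ is injective on this set.

List the elements in the third case as $v_1,\dots,v_n$, in order of weakly increasing length. Let $K_j$ be the quotient of $K$ in which each fiber of $\mu$ over the closed set $Y_{v_1}\cup\dots\cup Y_{v_j}$ is collapsed to a point. This is a compact tame set. By our choice of order, the nontrivial fibers collapsed are exactly those over $Y^\circ_{v_1},\dots,Y^\circ_{v_j}$. Thus $K_0=K$ and $K_n=Y_{sw}$.

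We claim that the images of the cells other than $C_{sv_l}$ and $C_{v_l}$, for $l\le j$, make $K_j$ a tame regular CW complex. Assume this for $j-1$, and write $v=v_j$. We apply Theorem~\ref{collapse} to $K_{j-1}\to K_j$, taking $a,b,c$ to be the images of $A_v,C_{sv},C_v$. No point of these three cells has yet been identified with any other point. Condition (1) is clear.

For (2), identify $a$ with $Y_v^\circ$. Each $y\in Y_v^\circ$ is uniquely $x_i(t_0)p$ with $t_0>0$ and $p\in M^\circ_{sv}$. By Lemma~\ref{basic}, $t_0$ and $p$ are tame functions of $y$. Set
\[
\theta(y,r)=\bigl(t,\ x_i(t')p\bigr),\qquad\text{where }(t,t')=\frac{t_0}{r\oplus(1-r)}\,(r,1-r).
\]
As $r$ runs through $[0,1]$, the pair $(t,t')$ runs once through the nonnegative solutions of $t\oplus t'=t_0$. So $\theta(y,\cdot)$ parametrizes $\mu^{-1}(y)$, starting in $A_v$ and ending in $C_{sv}$.

For (3), every closed cell of $K_{j-1}$ is the image of a closed cell $\overline\sigma$ of $K$. If the image contains $a$ and $b$, then $\overline\sigma$ contains $A_v$ and $C_{sv}$. Hence $\sigma=C_u$ for some $u\ge v$, and so $\overline\sigma\supseteq C_v$.

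This proves the claim, and the case $j=n$ completes the induction.
\end{proof}

\subsection{Links of cells}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Let $L$ be a link of $M_u^\circ$ in $M_w$. Its nonempty pieces $L_v^\circ$ are indexed by $v\in(u,w]$. Let $L_v$ be the union of the pieces indexed by $(u,v]$. It is compact because $M_v$ is closed.

By part (1), $M_v=CY_v$ is tamely homeomorphic to a half-space, with boundary $M_v\setminus M_v^\circ\supseteq M_u^\circ$. Near a point of $M_u^\circ$ it is also tamely homeomorphic to $\RR^{\ell(u)}\times CL_v$. By Lemma~\ref{desuspend}, $L_v$ is a tame ball. Comparing manifold boundaries shows that its interior is $L_v^\circ$. So $L$ is a tame regular CW complex with closure poset $(u,w]$.

The last sentence of Theorem~\ref{main} follows from Theorem~\ref{haupt}.
\end{proof}

\section{Proof of the existence theorem}\label{s:exist}

\subsection{An idempotent monoid for every Coxeter group}
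Choose a finite-dimensional real vector space $V$ with linearly independent elements $\alpha_i\in V^*$ and linearly independent elements $\alpha_i^\vee\in V$, such that $\alpha_j(\alpha_i^\vee)=-2\cos(\pi/m_{ij})$. The group $W$ acts by $s_iv=v-\alpha_i(v)\alpha_i^\vee$. Fix $\rho\in V$ with $\alpha_i(\rho)=1$ for all $i$. Then $\alpha_i(u\rho)$ is positive if $s_iu>u$ and negative otherwise, and $u\mapsto u\rho$ is injective.

Put $\eta_0(\tau)=-\tau\rho$. A \emph{path} is a continuous map $\eta:\RR\to V$ that agrees with $\eta_0$ for $\tau\ll0$. For $c\in[-\infty,\infty)$, define an operator on paths by
\[
T_i(c)\eta=\eta+g\,\alpha_i^\vee,\qquad g(\tau)=\max\Bigl(0,\ c-\min_{\sigma\le\tau}\alpha_i(\eta(\sigma))\Bigr).
\]
Let $M$ be the monoid generated by the operators $x_i(t)=T_i(\log t)$, $t\ge0$. The shifts $(\Lambda_l\eta)(\tau)=\eta(\tau+l)+l\rho$ fix $\eta_0$ and satisfy
\begin{equation}\label{shift}
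\Lambda_lT_i(c)=T_i(c+l)\Lambda_l .
\end{equation}

\begin{lemma}\label{inverse}
Axiom {\rm(L1)} holds with $\oplus=\max$. If $R$ is a reduced word for $w$ and $t\in\RR^R_{>0}$, then the path $f_R(t)\eta_0$ has velocity $-w\rho$ for $\tau\gg0$, and it determines $t$.
\end{lemma}

\begin{proof}
Let $h=\alpha_i\circ\eta$, and let $\underline h(\tau)=\min_{\sigma\le\tau}h(\sigma)$. Then $g=\max(\underline h,c)-\underline h$ is nondecreasing, and $h+g\ge c$. The function $\alpha_i\circ T_i(c)\eta=h+2g$ agrees with $h$ until $h$ first reaches $c$, and is at least $c$ afterwards. Its running minimum is therefore $\max(\underline h,c)$. Hence $T_i(c')T_i(c)$ adds $(\max(\underline h,c,c')-\underline h)\alpha_i^\vee$ to $\eta$. This gives (L1).

Suppose that $c$ is finite and that $\eta$ has eventual velocity $-u\rho$, with $s_iu>u$. Then $h\to-\infty$, and eventually $g=c-h$. So $T_i(c)\eta$ has eventual velocity $-s_iu\rho$. Moreover,
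\begin{equation}\label{future}
\min_{\sigma\ge\tau}\alpha_i\bigl(T_i(c)\eta(\sigma)\bigr)=c+g(\tau).
\end{equation}
Indeed, $h+2g\ge c+g(\tau)$ on $[\tau,\infty)$, with equality at the first $\sigma\ge\tau$ where $h(\sigma)=c-g(\tau)$. Since $g$ vanishes for $\tau\ll0$, formula \eqref{future} recovers $c$, $g$ and $\eta$ from $T_i(c)\eta$. Now use induction on the length of $R$.
\end{proof}

Write $T_R(c)=T_{i_1}(c_1)\cdots T_{i_m}(c_m)$ for $R=(i_1,\dots,i_m)$.

\begin{lemma}\label{braid}
Let $R$ and $R'$ be the two alternating words in $i,j$ of length $m=m_{ij}<\infty$. For each $c\in\RR^m$ there is $c'\in\RR^m$ with $T_R(c)=T_{R'}(c')$.
\end{lemma}

\begin{proof}
The Pitman transform of a continuous map $\kappa:[0,\tau_1]\to V$ with $\kappa(0)=0$ is
\[
\mathcal P_i\kappa(\tau)=\kappa(\tau)-\min_{0\le\sigma\le\tau}\alpha_i(\kappa(\sigma))\,\alpha_i^\vee .
\]
By \cite[Theorem 2.4]{BBO}, the products $\mathcal P_R$ and $\mathcal P_{R'}$ of these transforms are equal.

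Let $\Pi$ be the set of paths that agree with $\eta_0$ on $(-\infty,0]$. It is stable under $T_i(c)$ for $c\le0$. For $\eta\in\Pi$, let $\kappa\star\eta$ denote $\kappa$ followed by a translate of $\eta|_{[0,\infty)}$. Directly from the definitions,
\[
\mathcal P_i(\kappa\star\eta)=\mathcal P_i\kappa\star T_i(\gamma_i(\kappa))\eta,\qquad
\gamma_i(\kappa)=\min(\alpha_i\circ\kappa)-\alpha_i(\kappa(\tau_1))\le0 .
\]
Put $\kappa_m=\kappa$ and $\kappa_{k-1}=\mathcal P_{i_k}\kappa_k$. Applying $\mathcal P_R=\mathcal P_{R'}$ to $\kappa\star\eta$ shows that $T_R(c)=T_{R'}(c')$ on $\Pi$, where $c_k=\gamma_{i_k}(\kappa_k)$ and $c'$ is defined in the same way from $R'$.

Every $c\in\RR^m_{\le0}$ arises in this way. To see this, put $\eta_k=T_{i_k}(c_k)\eta_{k-1}=\eta_{k-1}+g_k\alpha^\vee_{i_k}$ for $1\le k\le m$. The reverse of $R$ is reduced, so \eqref{future} applies at each step. Choose $\tau_1>0$ such that each $\alpha_{i_k}\circ\eta_k$ is increasing on $[\tau_1,\infty)$, and set
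\[
\kappa_k(\tau)=\eta_k(\tau_1-\tau)-\eta_k(\tau_1),\qquad 0\le\tau\le\tau_1.
\]
By \eqref{future}, $\alpha_{i_k}(\eta_k(\tau_1))=c_k+g_k(\tau_1)$, and the minimum of $\alpha_{i_k}\circ\kappa_k$ on $[0,\tau]$ is $g_k(\tau_1-\tau)-g_k(\tau_1)$. Hence $\mathcal P_{i_k}\kappa_k=\kappa_{k-1}$. Since $g_k(0)=0$ and $\eta_k(0)=0$, we also get $\gamma_{i_k}(\kappa_k)=c_k$.

Now let $c\in\RR^m$ be arbitrary. By \eqref{shift}, for each $l\ge\max_k c_k$ there is $c'$ with $T_R(c)=T_{R'}(c')$ on $\Lambda_l\Pi$. This set contains $\eta_0$, so $c'$ is independent of $l$ by Lemma~\ref{inverse}. Every path lies in $\Lambda_l\Pi$ for large $l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exist}(1)]
The two lemmas and Theorem~\ref{tits}(1) give (L1) and (L2). They also show that each $p\in M$ is determined by $p\eta_0$. By induction on the length of $Q$, the path $f_Q(t)\eta_0$ depends continuously on $t\in\RR^Q_{\ge0}$, uniformly on each half-line $(-\infty,\tau]$. Its value at $\tau$ is a function of $(t,\tau)$ definable in $\RR_{\exp}$. So the set in (L3) is closed and tame. It is stable under scaling by \eqref{shift}.

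Finally, $f_Q(t)\eta_0-\eta_0$ is a sum of nonnegative, nondecreasing multiples of the linearly independent vectors $\alpha_i^\vee$, with one term for each letter of $Q$. It vanishes at $\tau$ exactly when every term vanishes on $(-\infty,\tau]$, that is, when $\tau\le-\log|t|$. Thus $f_Q(t)$ determines $|t|$.
\end{proof}

\begin{example}
Let $m_{12}=3$ and $z=e^\tau$. Then $x_1(a)x_2(b)x_1(c)\eta_0-\eta_0$ equals
\[
\log\bigl(1\oplus(a\oplus c)z\oplus abz^2\bigr)\,\alpha_1^\vee+\log\bigl(1\oplus bz\oplus bcz^2\bigr)\,\alpha_2^\vee .
\]
Hence $x_1(a)x_2(b)x_1(c)=x_2\bigl(\frac{bc}{a\oplus c}\bigr)\,x_1(a\oplus c)\,x_2\bigl(\frac{ab}{a\oplus c}\bigr)$. This is Lusztig's relation with $\max$ in place of $+$.
\end{example}

\subsection{Additive monoids in the absence of $H_3$}

\begin{lemma}\label{moment}
For each finite $m\ge3$, there is a real unipotent group with one-parameter subgroups $x_1,x_2$ whose nonnegative halves generate an additive semialgebraic Lusztig monoid of dihedral type $I_2(m)$.
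\end{lemma}

\begin{proof}
Consider pairs $(r,\nu)$, where $r\in\RR$ and $\nu$ is a linear functional on the polynomials of degree at most $m-2$. Multiply them by $(r,\nu)(r',\nu')=(r+r',\nu+\nu'_r)$, where $\nu'_r(\phi)=\nu'(\phi(\,\cdot+r))$. Put $x_1(t)=(t,0)$ and $x_2(t)=(0,t\,\mathrm{ev}_0)$. A product with nonnegative parameters describes an interval $[0,r]$ and a finitely supported positive measure on it. The group element records $r$ and the moments of orders $0,\dots,m-2$.

Axiom (L1) is clear. Axiom (L3) holds because $r$ and the moments are homogeneous polynomials in $t$, and $|t|$ is $r$ plus the total mass.

For (L2), the case $r=0$ is trivial. For $r>0$, define the \emph{index} of a measure by counting interior atoms twice and atoms at the endpoints once. Measures of index $k-1$ correspond bijectively to alternating words of length $k$ that contain the letter $1$, equipped with positive parameters.

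The Markov--Krein theorem \cite[Chapter II, \S\S2--3]{KS} says the following about the cone of moment vectors on $[0,r]$. A vector lies on the boundary if and only if it has a representing measure of index less than $m-1$, and it then has no other representing measure. An interior vector has exactly two representing measures of index $m-1$, one with an atom at $r$ and one without. These two cases correspond to the two words of length $m$, so the theorem is exactly (L2).
\end{proof}

\begin{proof}[Proof of existence in Theorem~\ref{exist}(2)]
For each pair with $m_{ij}<\infty$, choose a unipotent group $N_{ij}$ containing a Lusztig monoid generated by $x_i,x_j$. For $m_{ij}\le4$, use Proposition~\ref{km} in type $A_1\times A_1$, $A_2$ or $B_2$. For $m_{ij}\ge5$, use Lemma~\ref{moment}. Each braid move now acts on positive parameters by a semialgebraic bijection, namely the one that preserves the product of the block in $N_{ij}$.

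By hypothesis, each finite $W_J$ of rank three is reducible or of type $A_3$ or $B_3$. So there is a Lusztig monoid of type $W_J$ with the chosen rank two submonoids: a direct product, or $U_{\ge0}$ of type $A_3$, $B_3$ or $C_3$. By (L2) for these monoids and Theorem~\ref{tits}(2), every closed sequence of braid moves on reduced words acts as the identity. We may therefore identify the orthants $\RR^R_{>0}$, for all reduced words $R$ for $w$, with a single set $Z_w$. Put $Z=\bigsqcup_w Z_w$.

Concatenation gives a bijection $Z_u\times Z_v\to Z_{uv}$ whenever lengths add. For each $J\subseteq I$ this gives $Z=Z_J\times Z^J$. Here $Z_J$ is the union of the $Z_u$ with $u\in W_J$, and $Z^J$ is the union of the $Z_v$ with $v$ minimal in $W_Jv$. For $J=\{i\}$ we have $Z_J=\RR_{\ge0}$, and we let $x_i(t)$ act on $Z$ by adding $t$ in this factor. Let $M$ be the monoid of transformations of $Z$ that these generate.

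For $J=\{i,j\}$ with $m_{ij}<\infty$, the set $Z_J$ is the chosen monoid in $N_{ij}$, and $x_i(t)$ and $x_j(t)$ act on this factor by left multiplication. So every identity in $N_{ij}$ between products with nonnegative parameters also holds in $M$. For $R$ reduced and $t\in\RR^R_{>0}$, the map $f_R(t)$ sends the point $Z_e$ to $t\in Z_w$. This proves (L1) and (L2).

For (L3), fix the supports of $t$ and $t'$. Equality $f_Q(t)=f_{Q'}(t')$ requires that they have the same Demazure product. In that case, fix sequences of braid moves and nil-moves taking both supports to one reduced word. Equality holds exactly when the resulting parameters agree. Each move is semialgebraic, commutes with scaling and preserves the sum of the parameters. It remains to prove closedness.

Given a convergent sequence of solutions, pass to a subsequence with constant supports. The intermediate parameter vectors are bounded, so we may assume that they converge too. Each move is an identity in $\RR$ or in some $N_{ij}$. It persists in the limit, even if some parameters vanish there, and so the limiting identity holds in $M$.
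\end{proof}

\subsection{The obstruction in type $H_3$}

\begin{lemma}\label{lie}
Let $M$ be an additive Lusztig monoid with $W$ finite. Then $M$ embeds in a simply connected nilpotent Lie group $N$, with $x_i(t)=\exp(te_i)$. The Lie algebra $\nn$ is generated by the $e_i$ and graded by bracket length. For $J\subseteq I$, the dimension of the subalgebra $\nn_J$ generated by $\{e_j:j\in J\}$ is the length of the longest element of $W_J$.
\end{lemma}

\begin{proof}
For each $i$, every element of $M$ is uniquely $x_i(t)p$ with $t\ge0$, $p\in M_u^\circ$ and $s_iu>u$. So $M$ is left cancellative, and by symmetry it is right cancellative.

Let $w_0$ be the longest element. The set $M^\circ_{w_0}$ is an ideal of $M$ homeomorphic to a Euclidean space. Fix a point $g$ in it, and let $a\in M$. As $\epsilon\to0$, the map $p\mapsto p\,(\epsilon\cdot a)$ tends to the identity uniformly on a closed ball about $g$. By Brouwer's theorem its image contains $g$ for small $\epsilon$, and then $\epsilon^{-1}\cdot g\in Ma$. Thus $Ma\cap Mb\neq\emptyset$ for all $a,b\in M$. By Ore's theorem, $M$ embeds in a group of fractions $N=M^{-1}M$.

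We have $a^{-1}b=c^{-1}d$ exactly when $pa=p'c$ and $pb=p'd$ for some $p,p'\in M$. So, by definable choice, $N$ is a definable group. By Pillay's theorem \cite{Pi}, groups definable in an o-minimal expansion of the real field have Lie group structures for which definable homomorphisms are continuous. Hence $x_i(t)=\exp(te_i)$ for some $e_i\in\nn$. These subgroups generate $N$, so $N$ is connected and the $e_i$ generate $\nn$.

Scaling by $\frac12$ extends to a definable automorphism of $N$, whose differential multiplies brackets of length $k$ by $2^{-k}$. So $\nn$ is graded and nilpotent. The kernel of the universal covering of $N$ is discrete and stable under this contraction, so it is trivial.

Thus $N$ is a real unipotent algebraic group, and the maps $f_R$ are polynomial. By (L2), the submonoid generated by the $x_j(t)$ with $j\in J$ is semialgebraic, of dimension the length of the longest element of $W_J$. Its Zariski closure has the same dimension. That closure is a submonoid of $\exp\nn_J$ containing each $x_j(\RR)$, so it equals $\exp\nn_J$.
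\end{proof}

\begin{proof}[Proof of nonexistence in Theorem~\ref{exist}(2)]
Passing to a submonoid, suppose that $M$ is additive of type $H_3$, with $m_{12}=5$, $m_{23}=3$ and $m_{13}=2$. By Lemma~\ref{lie}, the algebras $\nn_{13}$, $\nn_{23}$, $\nn_{12}$ and $\nn$ have dimensions $2$, $3$, $5$ and $15$. Hence
\begin{equation}\label{serre}
[e_1,e_3]=(\ad e_2)^2e_3=(\ad e_3)^2e_2=0,
\end{equation}
and the graded pieces of $\nn_{12}$ have dimensions $(2,1,2)$ or $(2,1,1,1)$.

In the first case, $\nn_{12}$ is free nilpotent of step three. So $\exp\nn_{12}$ acts on the $(\xi,\zeta)$-plane, with $e_1$ and $e_2$ acting by the vector fields $\partial_\xi+\xi^2\partial_\zeta$ and $-\partial_\xi$. Let $R=(1,2,1,2,1)$. Each element $(x_1(1/n)x_2(1/n))^n$ has the form $f_R(t)$ with $|t|=2$. By compactness, so does their limit $\exp(e_1+e_2)$, which fixes the origin. But $x_2(t)$ preserves $\zeta$, and $x_1(t)$ strictly increases $\zeta$ for $t>0$. So $t_1=t_3=t_5=0$, and $e_1+e_2$ is a multiple of $e_2$. This contradicts $\dim\nn_{12}=5$.

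In the second case, all brackets of length five in $e_1,e_2$ vanish, and $(\ad e_2)^2e_1$ and $(\ad e_1)^2e_2$ are linearly dependent. Grade the free Lie algebra on $e_1,e_2,e_3$ by $\mathbb Z^3$, and replace the ideal of relations of $\nn$ by the span of the lexicographically leading components of its elements. This span is an ideal with the same codimension in each total degree. So the new quotient $\nn'$ has dimension $15$. It satisfies \eqref{serre}, its brackets of length five in $e_1,e_2$ vanish, and it satisfies either $(\ad e_2)^2e_1=0$ or $(\ad e_1)^2e_2=0$.

These relations include the Serre relations of affine type $G_2^{(1)}$ or $D_4^{(3)}$, respectively. So $\nn'$ is a quotient of the positive part $\nn^+$ of that affine Lie algebra \cite[Theorem 9.11]{Ka}. The table lists the roots of $\nn^+$ of height at most $8$, with multiplicity \cite[Chapters 6--8]{Ka}. Each root is written as its three simple root coefficients.
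\[
\begin{array}{c|l|l}
\text{height}&G_2^{(1)}&D_4^{(3)}\\ \hline
1&100,\ 010,\ 001&100,\ 010,\ 001\\
2&110,\ 011&110,\ 011\\
3&210,\ 111&120,\ 111\\
4&310,\ 211&130,\ 121\\
5&\underline{320},\ 311,\ 221&\underline{230},\ 131,\ 122\\
6&\underline{321},\ 321&\underline{231},\ 132\\
7&\underline{322},\ \underline{331},\ 421&\underline{232},\ \underline{241},\ 133\\
8&\underline{332},\ \underline{431}&\underline{233},\ \underline{242}
\end{array}
\]
We claim that the kernel of $\nn^+\to\nn'$ contains a nonzero vector of each underlined weight. In height $5$ this is one of our relations. If $y\ne0$ has weight $\gamma$, and $\beta$ is a positive real root with $\langle\gamma,\beta^\vee\rangle=-k<0$, then $(\ad e_\beta)^jy\ne0$ for $j\le k$, by $\mathfrak{sl}_2$-theory. For $G_2^{(1)}$, apply this with
\[
(\gamma,\beta,k)=(320,001,2),\ (320,011,1),\ (331,001,1),\ (331,100,3).
\]
For $D_4^{(3)}$, apply it with $(230,001,3)$, $(231,010,1)$ and $(232,010,2)$. This proves the claim.

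So $\nn'$ vanishes in height $8$, and hence in all greater heights. Counting the remaining entries gives $\dim\nn'\le13$, a contradiction.
\end{proof}

\section{Proof of the Davis--Hersh--Miller conjectures}\label{s:fibers}

\begin{proof}[Proof of Theorem~\ref{fibers}]
For $P\subseteq Q$, put $F_P^\circ=f_Q^{-1}(p)\cap\RR^P_{>0}$. By Lemma~\ref{basic}, this set is nonempty exactly when $\delta(P)=w$. For such $P$, let
\[
F_P=f_P^{-1}(p)=\bigcup_{P'\subseteq P}F^\circ_{P'}.
\]
This set is compact by (L3). We show that it is a semialgebraic ball with interior $F_P^\circ$.

Turn $P$ into a reduced word by braid moves and nil-moves. By Proposition~\ref{km}, a braid move acts on positive parameters by a semialgebraic diffeomorphism. For a nil-move, use the diffeomorphism $(a,b)\mapsto(a+b,\ a/(a+b))$ and set the second coordinate aside. We obtain a semialgebraic diffeomorphism
\begin{equation}\label{trivial}
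\RR^P_{>0}\longrightarrow M_w^\circ\times(0,1)^{\#P-\ell(w)}
\end{equation}
whose first component is $f_P$. In particular, $F_P^\circ$ is semialgebraically homeomorphic to $\RR^{\#P-\ell(w)}$.

Now let $t\in F^\circ_{P'}$ with $P'\subseteq P$. The map $f_P$ sends all of $\RR^P$ into the Schubert variety of $w$, and it sends $t$ into the open cell $X_w^\circ$. So on a neighborhood of $t$ in $\RR^P$, it is a smooth semialgebraic map to $X_w^\circ\cong\RR^{\ell(w)}$. By \eqref{trivial} for $P'$, its differential at $t$ is already surjective in the $P'$ directions.

By the implicit function theorem, the equation $f_P=p$ near $t$ expresses $\ell(w)$ of the coordinates in $P'$ as smooth semialgebraic functions of all the other coordinates. Hence $F_P$ near $t$ is semialgebraically homeomorphic to
\[
\RR^{\#P'-\ell(w)}\times\RR_{\ge0}^{P\setminus P'}
\]
near the origin. So $F_P$ is a semialgebraic manifold with boundary, and its interior is $F_P^\circ$. It is a semialgebraic ball by Lemma~\ref{recognize}.

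Thus $f_Q^{-1}(p)$ is a regular CW complex whose closure poset is $\{P\subseteq Q:\delta(P)=w\}$, ordered by inclusion. If $\delta(Q)=w$, the fiber is the ball $F_Q$. Otherwise, by \cite[Theorem 3.7 and Corollary 3.8]{KM}, the subword complex $\{Q\setminus P:\delta(P)\ge w\}$ is a ball whose interior faces are the sets $Q\setminus P$ with $\delta(P)=w$. The order complex of the poset of interior faces is a deformation retract of the interior of this ball, so it is contractible. The fiber is homeomorphic to that order complex.
\end{proof}

\begin{thebibliography}{DHM}

\bibitem[BH1]{BH1} H. Bao and X. He, \emph{Product structure and regularity theorem for totally nonnegative flag varieties}, Invent. Math. 237 (2024).

\bibitem[BH2]{BH2} H. Bao and X. He, \emph{Total positivity in twisted product of flag varieties}, arXiv:2211.11168.

\bibitem[BBO]{BBO} P. Biane, P. Bougerol and N. O'Connell, \emph{Littelmann paths and Brownian paths}, Duke Math. J. 130 (2005).

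\bibitem[Bj]{Bj} A. Bj\"orner, \emph{Posets, regular CW complexes and Bruhat order}, European J. Combin. 5 (1984).

\bibitem[BB]{BB} A. Bj\"orner and F. Brenti, \emph{Combinatorics of Coxeter groups}, Springer, 2005.

\bibitem[Ch]{Ch} R. Chhaibi, \emph{Littelmann path model for geometric crystals, Whittaker functions on Lie groups and Brownian motion}, arXiv:1302.0902.

\bibitem[DHM]{DHM} J. F. Davis, P. Hersh and E. Miller, \emph{Fibers of maps to totally nonnegative spaces}, arXiv:1903.01420.

\bibitem[vdD]{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge Univ. Press, 1998.

\bibitem[FS]{FS} S. Fomin and M. Shapiro, \emph{Stratified spaces formed by totally positive varieties}, Michigan Math. J. 48 (2000).

\bibitem[GKL]{GKL} P. Galashin, S. N. Karp and T. Lam, \emph{Regularity theorem for totally nonnegative flag varieties}, J. Amer. Math. Soc. 35 (2022).

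\bibitem[HX1]{HX1} X. He and K. Xie, \emph{Total positivity in twisted flag varieties}, arXiv:2602.09350.

\bibitem[HX2]{HX2} X. He and K. Xie, \emph{Regularity of totally nonnegative wonderful compactification}, arXiv:2610.16332.

\bibitem[He]{He} P. Hersh, \emph{Regular cell complexes in total positivity}, Invent. Math. 197 (2014).

\bibitem[Ka]{Ka} V. G. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge Univ. Press, 1990.

\bibitem[KS]{KS} S. Karlin and W. J. Studden, \emph{Tchebycheff systems: with applications in analysis and statistics}, Interscience, 1966.

\bibitem[KM]{KM} A. Knutson and E. Miller, \emph{Subword complexes in Coxeter groups}, Adv. Math. 184 (2004).

\bibitem[Ku]{Ku} S. Kumar, \emph{Kac--Moody groups, their flag varieties and representation theory}, Birkh\"auser, 2002.

\bibitem[Lu1]{Lu1} G. Lusztig, \emph{Total positivity in reductive groups}, in Lie theory and geometry, Birkh\"auser, 1994.

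\bibitem[Lu2]{Lu2} G. Lusztig, \emph{Positive structures in Lie theory}, arXiv:1812.09313.

\bibitem[Pi]{Pi} A. Pillay, \emph{On groups and fields definable in o-minimal structures}, J. Pure Appl. Algebra 53 (1988).

\bibitem[Re]{Re} N. Reading, \emph{The cd-index of Bruhat intervals}, Electron. J. Combin. 11 (2004).

\bibitem[Ro]{Ro} M. Ronan, \emph{Lectures on buildings}, Academic Press, 1989.

\bibitem[RT]{RT} M. Ronan and J. Tits, \emph{Building buildings}, Math. Ann. 278 (1987).

\bibitem[RS]{RS} C. P. Rourke and B. J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem[Sh1]{Sh1} M. Shiota, \emph{O-minimal Hauptvermutung for polyhedra I}, Invent. Math. 196 (2014).

\bibitem[Sh2]{Sh2} M. Shiota, \emph{O-minimal Hauptvermutung for polyhedra II}, arXiv:1310.5489.

\bibitem[SY]{SY} M. Shiota and M. Yokoi, \emph{Triangulations of subanalytic sets and locally subanalytic manifolds}, Trans. Amer. Math. Soc. 286 (1984).

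\bibitem[Wi]{Wi} A. J. Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. 9 (1996).

\end{thebibliography}

\end{document}
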